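\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ev}{ev}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title[Below the Weyl law on $GL(n)$]{Below the Weyl law on $GL(n)$:\\
The cohomological forms of prime power conductor.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cohomological cusp forms on $GL(3)$ occupy a single point of each odd-weight
family of generalized principal series. We show that they are sparser, by a
power, than the Plancherel mass of a unit interval about that point, whatever
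ramification is prescribed at a fixed prime $p$. The same holds on $GL(n)$ for
all $n\ge3$, and in particular for newforms of conductor $p^a$. The main step is
a theorem on Iwasawa algebras: if $K$ is a compact $p$-adic Lie group with simple
Lie algebra and $M$ is a finitely generated torsion $\F_p[[K]]$-module, then
$\dim M_H\ll[K:H]^{1-\delta}$ for \emph{every} open subgroup $H$. This gives
power-saving error terms for the rational and mod $p$ Betti numbers of
non-normal congruence subgroups of $p$-power level in any simple group.
\end{abstract}

\maketitle

\section{Introduction}

A generalized principal series form on $GL(3)$ has a weight $d\ge2$ and a
spectral parameter $r\in i\R$. Buttcane \cite{Bu} counted the level-one forms
with $r$ in a long interval, using a Kuznetsov formula whose spectral density
near $r=0$ is $\asymp d^3$, and observed that the method stops at intervals of
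roughly unit length. The forms of most interest in arithmetic, however, lie at
one point: for $d$ odd and $r=0$ they contribute to cohomology, and they include
the symmetric squares of holomorphic forms. Computations \cite{AGG,AP} suggest
that they are very rare. Our aim is to bound their number by a power less than
the mass of a unit interval, with arbitrary ramification at one prime. The
argument runs
\[
\text{Radon inversion mod }p\ \Rightarrow\ \text{transport inequality}\
\Rightarrow\ \text{coinvariants}\ \Rightarrow\ \text{cusp forms}.
\]

Let $V$ be an irreducible algebraic representation of $SL(n)$. Write
$\mathcal A(V)$ for the set of cuspidal automorphic representations $\pi$ of
$GL(n,\A_\Q)$ with central character trivial on $\R^+$ and
$H^*(\mathfrak{sl}_n,SO(n);\pi_\infty\otimes V)\ne0$.

\begin{thm}\label{thm:Main}
Let $n\ge3$, let $p$ be a prime and let $N$ be prime to $p$. There is
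$\delta_0=\delta_0(n,p)>0$ for which the following hold, with implied constants
depending only on $n$, $p$ and $N$.
\begin{enumerate}
\item[(a)] For all $a\ge0$ and all $V$, the number of $\pi\in\mathcal A(V)$ with
conductor dividing $Np^a$ and any given central character is
\[ \ll\bigl(p^{(n-1)a}\dim V\bigr)^{1-\delta_0}. \]
\item[(b)] For every irreducible smooth representation $\tau$ of $GL(n,\Z_p)$
and all $V$, the number of $\pi\in\mathcal A(V)$ such that $\pi_p$ contains
$\tau$ and the conductor away from $p$ divides $N$ is
\[ \ll(\dim\tau\,\dim V)^{1-\delta_0}. \]
\end{enumerate}
\end{thm}

In both parts $\delta_0=0$ is the trivial bound. For $n=3$ the forms of weight
$d$ at $r=0$ belong to the $V$ of highest weight
$(\frac{d-3}2,0,-\frac{d-3}2)$, whose dimension is $(\frac{d-1}2)^3$. So there
are $O\bigl((p^{2a}d^3)^{1-\delta_0}\bigr)$ of them on $\Gamma_0(p^a)$, while
the interval $|r|\le1$ has Plancherel mass $\asymp p^{2a}d^3$.

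The difficulty is that $\pi_\infty$ is tempered but not isolated in the tempered
spectrum. In the level aspect, the trace formula saves a power for non-tempered
representations \cite{SX,ABB}. For the present ones it improves the trivial
bound from $O$ to $o$ \cite{FL2}, but has not produced a power. The known power
savings are $p$-adic, and come in two kinds. First, Calegari and Emerton
\cite{CE} treated the \emph{principal} congruence subgroups $\Gamma(p^a)$ of any
semisimple group, using Harris' estimate \cite{Ha} for Iwasawa modules; see also
\cite{BLLS}. For $n=3$ their bound is $p^{7a}$, against an index
$\asymp p^{8a}$. This says nothing about $\Gamma_0(p^a)$, whose index is only
$\asymp p^{2a}$. Second, Marshall \cite{Ma} bounded coinvariants along
particular non-normal subgroups of products of $SL(2,\Z_p)$ and deduced a saving
in the weight on $GL(2)$ over number fields. Hu \cite{Hu} improved his exponent,
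and Fu \cite{Fu} reached the sharp bound for Bianchi forms by working in
characteristic zero. Further work on algebraic coefficients includes \cite{GS}
and, for Galois cohomology in higher rank, \cite{Ze}.

The point of Theorem \ref{thm:Main} is its dependence on $a$ and $\tau$. We know
of no earlier power saving in the conductor, or in an individual type, for any
$n\ge3$. It comes from extending Harris' estimate, with a smaller exponent, to
all open subgroups (Theorem \ref{thm:Coinv}). That result is not special to
$GL(n)$, and it holds in characteristic $p$.

The idea of comparing a subgroup with many nearby conjugates is Marshall's, who
used inclusion--exclusion on tori in $SL(2)$. We replace inclusion--exclusion by
a subadditivity property of relation modules, which needs no knowledge of how
the conjugates overlap. Applied to a two-parameter family of subgroups, it shows
that whatever is saved by shrinking a subgroup toward the identity is also
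saved, up to a constant factor, by raising its level. Summing this inequality
over many scales and inducting on dimension leads back to principal congruence
subgroups. Our reduction to subgroups close to a Lie subalgebra is an elementary
version of the approximation principle of Finis and Lapid \cite{FL1}.

The exponent is very small, and the method does not reach $r\ne0$. These limits
are discussed in section \ref{sect:Limits}.

\section{Some notation for $p$-adic groups}
\label{sect:Notation}

Let $K$ be a compact $p$-adic Lie group, with Lie algebra $\g$ of dimension
$D\ge1$ over $\Q_p$. Fix a $K$-stable lattice $L\subset\g$, small enough that
$[L,L]\subset p^2L$ and that the exponential map identifies $L$ with an open
normal uniform subgroup $U$ of $K$. We regard $U$ as the set $L$ with the
Campbell--Hausdorff product $x*y$. The principal congruence subgroups are
$U_j=p^jL$, and we rescale the bracket to
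\[ \{x,y\}=p^{-2}[x,y],\qquad \{L,L\}\subset L. \]

Put $\Lambda=\Z_p[[U]]$ and $\Omega=\F_p[[U]]$. The letter $M$ denotes a
finitely generated right module, and $M_H$ its coinvariants under an open
subgroup $H$. A module for $K$ is called torsion if it is torsion for $U$. For a
non-zero $\Omega$-module $M$, we measure the saving at an open subgroup
$H\subset U$ by
\[ \ell(H)=\log_p\frac{[U:H]\dim M_U}{\dim M_H}. \]
Conjugate subgroups of $U$ have the same saving.

A \emph{summand} is a direct summand of the $\Z_p$-module $L$. The summands form
a compact space, two being close when they agree modulo a high power of $p$. A
set $\mathcal Y$ of summands is \emph{admissible} if it is closed, contains
every summand of each of its members, and has no member that is a non-zero ideal
of $L$.

A summand $Y$ is a \emph{subalgebra modulo $p^S$} if $\{Y,Y\}\subset Y+p^SL$. In
that case we put, for $0\le j\le s\le S$,
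\[
Y_j=\{x\in Y\mid \{x,L\}\subset Y+p^jL\},\qquad H(j,s)=Y_j+p^sL.
\]
Note that $p^jY\subset Y_j$. We check in section \ref{sect:CH} that $H(j,s)$ is
a subgroup, and we abbreviate $\ell(j,s)=\ell(H(j,s))$.

\section{Results}

The starting point, in section \ref{sect:Radon}, is an inversion statement for a
Radon transform with values in $\F_p$.

\begin{prop}\label{prop:Radon}
There is an integer $m=m(p,D)\ge1$ with the following property. Let $u\le D$ and
$A=(\Z/p^m)^u$. Every function $F:\End(A)\times A\to\F_p$ such that
$F(\phi,y)$ depends only on $\phi\bmod p$ can be written as
\[ F(\phi,y)=\sum_{w\in A}f_w\bigl(y+\phi(w)\bigr),\qquad f_w:A\to\F_p. \]
\end{prop}

Fix this $m$, and set
\[ \kappa=p^{2mD},\qquad \eta=(100\kappa m)^{-D},\qquad \delta=\frac{\eta}{2D}. \]
These depend only on $p$ and $D$. Section \ref{sect:Transport} turns Radon
inversion into a comparison between the two directions of the family $H(j,s)$.

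\begin{prop}\label{prop:Transport}
Let $M$ be a non-zero finitely generated $\Omega$-module, and let $Y$ be a
subalgebra modulo $p^S$. If $j\ge m$ and $2j+2m\le s\le S-m$, then
\[ \ell(j+1,s)-\ell(j,s)\le\kappa\bigl(\ell(j,s+m)-\ell(j,s)\bigr). \]
\end{prop}

We sum this inequality in section \ref{sect:Technical}, and obtain the technical
form of our bound.

\begin{thm}\label{thm:Technical}
Let $M$ be a non-zero finitely generated torsion $\Omega$-module and
$\mathcal Y$ an admissible set. If an open subgroup $H$ of $U$ lies in $Y+p^RL$
with $Y\in\mathcal Y$, then
\[ \ell(H)\ge\eta R-O_{L,M,\mathcal Y}(1). \]
\end{thm}

The summand is eliminated in section \ref{sect:Coinv}.

\begin{thm}\label{thm:Coinv}
Let $M$ be a finitely generated torsion $\F_p[[K]]$-module.
\begin{enumerate}
\item[(a)] If $\g$ is simple, then for all open subgroups $H\subset K$,
\[ \dim M_H\ll_{K,M}[K:H]^{1-\delta}. \]
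\item[(b)] Let $\g$ be arbitrary, and let $\Delta\subset K$ be a closed subgroup
whose Lie algebra contains no non-zero ideal of $\g$. Then for $H=\Delta U_R$,
\[ \dim M_H\ll_{K,L,M,\Delta}[K:H]\,p^{-\eta R}. \]
\end{enumerate}
\end{thm}

Section \ref{sect:Cohomology} applies this to cohomology. Let $\Gamma$ be a dense
subgroup of $K$ which has a classifying space with finite skeleta, and put
$\Gamma_H=\Gamma\cap H$, so that $[\Gamma:\Gamma_H]=[K:H]$. Let $\tau$ be an
irreducible smooth representation of $H$ over $\overline\Q_p$. If $K$ is open in
the $\Q_p$-points of a connected split semisimple group, let $V$ be any
irreducible algebraic representation of that group. Otherwise let $V$ be
trivial.

\begin{thm}\label{thm:Cohomology}
Suppose $\g$ is simple, and fix $i\ge0$. There is a constant $\beta_i$ such that
for all open $H\subset U$ and all $\tau$, $V$ as above,
\begin{align}
\label{eq:ModP}
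\dim H^i(\Gamma_H,\F_p)&=\beta_i\,[K:H]+O\bigl([K:H]^{1-\delta}\bigr),\\
\label{eq:CharZero}
\dim H^i(\Gamma_H,\tau\otimes V)&=b_i^{(2)}(\Gamma)\,X+O\bigl(X^{1-\delta/2}\bigr),
\end{align}
where $X=[K:H]\dim\tau\dim V$ and $b_i^{(2)}$ is the $L^2$-Betti number. The
implied constants are independent of $H$, $\tau$ and $V$. If
$b^{(2)}_i(\Gamma)=0$, then \eqref{eq:CharZero} holds for all open $H\subset K$.
\end{thm}

For instance, $\Gamma$ may be an infinite arithmetic subgroup of an absolutely
almost simple group $G$ over a number field $F$, and $K$ its closure in
$G(F_{\mathfrak p})$ for a prime $\mathfrak p\mid p$. The case of $SL(n)$ over
$\Q$ gives Theorem \ref{thm:Main} in section \ref{sect:CuspForms}.

\section{Background}

\subsection{The Campbell--Hausdorff series}
\label{sect:CH}

The terms of degree $k$ in the Campbell--Hausdorff series are combinations of
iterated brackets whose coefficients have valuation at least $-\frac{k-1}{p-1}$
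\cite[Ch.~II, \S8]{Bou}. Hence
\[ x*y=x+y+\sum_{k\ge2}p^{k-1}P_k(x,y), \]
with $P_k$ a $\Z_p$-combination of iterated braces of length $k$. It follows
that a submodule $B\subset L$ with $\{B,B\}\subset B$ is a subgroup. If
$J\subset B$ is a submodule containing $\{B,B\}$, the projection of $B$ onto the
additive group $B/J$ is a group homomorphism. The cosets of $U_s$ are the sets
$x+p^sL$, so the index of a subgroup that is also a lattice may be computed
additively. Powers in $U$ are scalar multiples in $L$. For $x,y\in p^sL$ we have
\begin{align}
\label{eq:Product}
x*y&\equiv x+y\pmod{p^{2s+1}L},\\
\label{eq:Commutator}
x*y*(-x)*(-y)&\equiv p^2\{x,y\}\pmod{p^{3s}L},
\end{align}
and conjugation by $g\in U$ is the linear map $\exp(p^2\{g,\cdot\})$.

Suppose $Y$ is a subalgebra modulo $p^S$, and put $T=L/Y$. For $x\in Y+p^SL$ the
map $\{x,\cdot\}$ induces an endomorphism $\alpha(x)$ of $T/p^ST$. Then $\alpha$
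is a homomorphism of Lie rings which kills $p^SL$, and $Y_j$ consists of the
$x\in Y$ with $\alpha(x)\equiv0\bmod p^j$. Therefore
\begin{equation}\label{eq:YjYj}
\{Y_j,Y_j\}\subset Y_{\min(2j,S)}+p^SL.
\end{equation}
In particular $H(j,s)$ is closed under braces, and is a subgroup.

\subsection{Iwasawa modules}

The rings $\Lambda$ and $\Omega$ are Noetherian domains. The graded ring of
$\Omega$ for the powers of its maximal ideal is a polynomial ring
$\F_p[b_1,\dots,b_D]$, where $b_i$ is the class of $g_i-1$ and the $g_i$ form a
basis of $L$ \cite[Ch.~7]{DDMS}. A finitely generated torsion $\Omega$-module is
a quotient of a finite sum of modules $\Omega/a\Omega$ with $a\ne0$, and
likewise for $\Lambda$.

Let $C\subset B$ be open subgroups of $U$. By Nakayama's lemma, an
$\Omega$-module $M$ is generated over the local ring $\F_p[[B]]$ by $\dim M_B$
elements. So $\dim M_B\le\dim M_C\le[B:C]\dim M_B$, which is to say
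\begin{equation}\label{eq:Monotone}
0\le\ell(B)\le\ell(C)\le\ell(B)+\log_p[B:C].
\end{equation}

For torsion $M\ne0$ we have Harris' estimate \cite{Ha,BLLS}
\begin{equation}\label{eq:Harris}
\ell(U_j)\ge j-O_M(1).
\end{equation}
To recall why, let $M=\Omega/a\Omega$, and let $\sigma\ne0$ be the symbol of
$a$. The graded module of $M_{U_j}$ is a quotient of
$\F_p[b_1,\dots,b_D]/(\sigma,b_1^{p^j},\dots,b_D^{p^j})$. This ring is spanned
by the monomials with all exponents below $p^j$ that are not divisible by the
leading monomial of $\sigma$. There are at most $p^{(D-1)j}\deg\sigma$ of them.

\subsection{Cohomology and cusp forms}
\label{sect:Quoted}

We quote the following facts.
\begin{enumerate}
\item If $\Gamma$ has a classifying space with finite skeleta, and $\Gamma_j$ is
a decreasing chain of normal subgroups of finite index with trivial
intersection, then
$\dim H^i(\Gamma_j,\Q)/[\Gamma:\Gamma_j]\to b_i^{(2)}(\Gamma)$ \cite{Lu}.
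Arithmetic groups have such classifying spaces \cite{BS}.
\item All $L^2$-Betti numbers of a lattice vanish when the ambient connected
linear semisimple Lie group has no discrete series \cite{Bo2,Ga}. This applies
to $SL(n,\R)$ for $n\ge3$.
\item For a congruence subgroup $\Gamma'\subset SL(n,\Z)$, the
$(\mathfrak{sl}_n,SO(n))$-cohomology of the space of cusp forms on
$\Gamma'\backslash SL(n,\R)$, tensored with $V$, embeds naturally in
$H^*(\Gamma',V)$ \cite{Bo1}.
\item A cuspidal representation of $GL(n,\A_\Q)$ of conductor dividing $q$ has a
non-zero vector fixed by the group $K_1(q)$ of matrices in $GL(n,\widehat\Z)$
with last row congruent to $(0,\dots,0,1)$ modulo $q$ \cite{JPS}.
\end{enumerate}

\section{Radon Inversion}
\label{sect:Radon}

We prove Proposition \ref{prop:Radon}. It is a density statement for subtori of
a formal torus, related to Chai's rigidity theorem \cite{Ch}, but the case we
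need has a direct proof.

Let $Z=\Z_p^u$. We first claim that the locally constant functions
$Z\times Z\to\F_p$ are spanned by those of the form $(y,x)\mapsto f(y+wx)$, with
$w\in\Z_p$ and $f$ locally constant. If not, some non-zero linear functional
$\mu$ kills all of the latter. Products of binomial coefficients form a basis of
the locally constant functions, so in multi-index notation the series
\[
\Phi(\xi,\zeta)=\int(1+\xi)^y(1+\zeta)^x\,d\mu(y,x)
=\sum_{a,b}c_{a,b}\,\xi^a\zeta^b
\]
is non-zero. If $q$ is a power of $p$, then $(1+\xi_i)^q=1+\xi_i^q$, so the
choice $w=q$ gives
\[ \Phi(\xi_1,\dots,\xi_u,\xi_1^q,\dots,\xi_u^q)=0. \]
Choose $c_{a,b}\ne0$ with $b_1+\dots+b_u$ minimal, and take $q>\max a_i$. If
$a'+qb'=a+qb$, then $b_i'\le b_i$ for every $i$. If also $c_{a',b'}\ne0$,
minimality forces $(a',b')=(a,b)$. So the coefficient of $\xi^{a+qb}$ in the
last display is $c_{a,b}$. This contradiction proves the claim.

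Now let $x_1,\dots,x_u$ be the columns of $\phi\in\End(Z)$. A locally constant
function of $(y,x_1,\dots,x_u)$ is a finite sum of products of a function of
$(y,x_1)$ and a function of the other columns. By the claim, it is a finite sum
of locally constant functions of $(y+w_1x_1,x_2,\dots,x_u)$, for various $w_1$.
After $u$ such steps it is a finite sum of locally constant functions of
$y+\phi(w)$, for various $w\in Z$.

There are only finitely many functions of $\phi\bmod p$ with $u\le D$. Decompose
each one in this way, and take $m$ so large that all the functions on $Z$ that
occur factor through $Z/p^mZ$. Each term then depends only on $\phi$, $y$ and
$w$ modulo $p^m$, as required.

\section{The Transport Inequality}
\label{sect:Transport}

There are three steps in the proof of Proposition \ref{prop:Transport}. We show
that the loss of coinvariants is subadditive, we realize the maps
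$(\phi,y)\mapsto y+\phi(w)$ by conjugation in $U$, and we combine the two.

\subsection{Subadditivity}

Let $B\subset U$ be an open subgroup. For an open subgroup $C\subset B$, define
\begin{equation}\label{eq:Defect}
e(C)=[B:C]\dim M_B-\dim M_C=[B:C]\bigl(1-p^{\ell(B)-\ell(C)}\bigr)\dim M_B.
\end{equation}

\begin{lem}\label{lem:Subadditive}
Let $C'$ and the finitely many $C_w$ be open subgroups of $B$. Suppose that
every function $B/C'\to\F_p$, viewed on $B$, is a sum of functions on the sets
$B/C_w$. Then $e(C')\le\sum_we(C_w)$.
\end{lem}

\begin{proof}
Put $k=\dim M_B$ and write $M=\F_p[[B]]^k/\mathcal R$. Then $M_C$ is the
quotient of $\F_p[B/C]^k$ by the image of $\mathcal R$, so this image has
dimension $e(C)$. View $\F_p[[B]]$ as the dual of the locally constant functions
on $B$. The hypothesis shows that an element which vanishes in every
$\F_p[B/C_w]$ also vanishes in $\F_p[B/C']$. Hence the image of $\mathcal R$ in
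$\F_p[B/C']^k$ is a quotient of its image in $\bigoplus_w\F_p[B/C_w]^k$. The
latter has dimension at most $\sum_we(C_w)$.
\end{proof}

\subsection{The conjugates}

Let $j$ and $s$ be as in the proposition, and put
\[ B=H(j,s),\qquad J=H(j+m,s+m),\qquad A=T/p^mT. \]
Define an additive map
\[
\iota:B\to\End(A)\times A,\qquad
\iota(x+p^sy)=\bigl(p^{-j}\alpha(x),\,\bar y\bigr)\qquad(x\in Y_j,\ y\in L),
\]
where the bar denotes the image in $A$. This is well defined: if $x+p^sy=0$,
then $y\in Y$ because $Y$ is a summand, and $x\in p^sY\subset Y_{j+m}$. The
kernel of $\iota$ is $J$. By \eqref{eq:YjYj} and the definition of $Y_j$,
\[ \{B,B\}\subset(Y_{2j}+p^SL)+p^s(Y+p^jL)+p^{2s}L\subset J, \]
so $\iota$ is a group homomorphism. Writing $\iota(z)=(\phi,\bar y)$, we obtain
for each $w\in A$ a surjective homomorphism
\[ \ev_w:B\to A,\qquad \ev_w(z)=\bar y+\phi(w). \]
Let $C_w$ be its kernel. Then $C_0=H(j,s+m)$. The kernel of
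$z\mapsto\phi\bmod p$ is $C'=H(j+1,s)$.

\begin{lem}\label{lem:Conjugate}
Every $C_w$ is conjugate to $C_0$ in $U$.
\end{lem}

\begin{proof}
Lift $w$ to $v\in L$, and put $g=p^{s-j-2}v\in U$. Conjugation by $g$ is the map
$\theta=\exp(p^{s-j}\{v,\cdot\})$. Its terms of degree at least two are
divisible by $p^{2(s-j)-1}$, and $2(s-j)-1\ge s+m$. Also $2s-j\ge s+m$. So for
$z=x+p^sy\in B$,
\[ \theta(z)\equiv z-p^{s-j}\{x,v\}\pmod{p^{s+m}L}. \]
Since $x\in Y_j$, we can write $\{x,v\}=x'+p^jy'$ with $x'\in Y$ and $y'\in L$,
and then $\bar y'=\phi(w)$. Moreover $p^{s-j}x'\in Y_{j+m}$, as $s-j\ge j+m$.
Hence $\theta(z)\in B$ and
\[ \iota(\theta(z))=\bigl(\phi,\ \bar y-\phi(w)\bigr). \]
The same computation applies to $-v$, so $\theta(B)=B$. Finally
$\ev_w\circ\,\theta=\ev_0$, which gives $C_w=\theta(C_0)$.
\end{proof}

\subsection{Conclusion}

Pulling Proposition \ref{prop:Radon} back along $\iota$ gives the hypothesis of
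Lemma \ref{lem:Subadditive}. Put
\[ \lambda_1=p^{\ell(j,s)-\ell(j+1,s)},\qquad \lambda_2=p^{\ell(j,s)-\ell(j,s+m)}. \]
Each of the $|A|$ subgroups $C_w$ has index $|A|$ in $B$, and has saving
$\ell(j,s+m)$ by Lemma \ref{lem:Conjugate}. So \eqref{eq:Defect} gives
\[ [B:C'](1-\lambda_1)\le|A|^2(1-\lambda_2). \]
By \eqref{eq:Monotone}, $\lambda_1,\lambda_2\le1$ and
$\lambda_1^{-1}\le[B:C']$. As $|A|^2\le\kappa$, we find
\[
-\log\lambda_1\le\frac{1-\lambda_1}{\lambda_1}\le\kappa(1-\lambda_2)
\le-\kappa\log\lambda_2,
\]
which is Proposition \ref{prop:Transport}.

\section{The Technical Bound}
\label{sect:Technical}

We prove Theorem \ref{thm:Technical} in the more precise form
\begin{equation}\label{eq:Induction}
\ell(H)\ge\eta_tR-O(1),\qquad \eta_t=(100\kappa m)^{-t},
\end{equation}
by induction on the rank $t$ of $Y$. Implied constants depend only on $L$, $M$
and $\mathcal Y$, and we may assume that $R$ is large. When $t=0$ we have
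$H\subset U_R$, and \eqref{eq:Induction} follows from \eqref{eq:Monotone} and
\eqref{eq:Harris}. So let $t\ge1$.

\subsection{Reduction to an approximate subalgebra}

Put $s=\lfloor R/3\rfloor$ and $b=\lfloor R/12\rfloor$. Fix a projection
$L\to Y$, and let $Y_H$ be the $\Z_p$-span of the image of $H$.

Suppose first that $Y_H$ does not contain $p^bY$. By the theory of elementary
divisors, $Y_H\subset Y'+p^bY$ for a summand $Y'\subset Y$ of rank $t-1$. Then
$H\subset Y'+p^bL$, and the induction hypothesis gives
$\ell(H)\ge\eta_{t-1}R/12-O(1)$, which is enough.

Suppose instead that $Y_H\supset p^bY$. For $x,y\in H$, the group commutator of
$p^sx$ and $p^sy$ lies in $H\subset Y+p^{3s}L$. By \eqref{eq:Commutator}, and
since $Y$ is a summand,
\[ \{x,y\}\in Y+p^{s-2}L. \]
Elements of $H$ agree with their projections modulo $p^RL$, so by bilinearity
the same holds for $x,y\in Y_H$. Thus $Y$ is a subalgebra modulo $p^S$, where
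\[ S=s-2-2b\ge R/6-3. \]
Since $H\subset H(0,S)$, we have $\ell(H)\ge\ell(0,S)$. It remains to bound this
from below.

\subsection{Summing over scales}

Put
\[
i_0=\Bigl\lceil\frac S{2m}\Bigr\rceil,\qquad
i_1=\Bigl\lfloor\frac Sm\Bigr\rfloor,\qquad
h=\Bigl\lfloor\frac S{8\kappa m}\Bigr\rfloor,\qquad
\Sigma_j(I)=\sum_{i=i_0}^{I}\ell(j,mi).
\]
As $S$ is large, $2h+4m\le S/2$. So Proposition \ref{prop:Transport} applies at
$(j,mi)$ whenever $m\le j<m+h$ and $i_0\le i<i_1$. Let $i_0\le I\le i_1-\kappa$,
and sum the proposition over $i_0\le i\le I$. The right side telescopes, and
$\ell(j,\cdot)$ is non-negative and non-decreasing, so
\[
\Sigma_{j+1}(I)\le\Sigma_j(I)+\kappa\,\ell\bigl(j,m(I+1)\bigr)
\le\Sigma_j(I+\kappa).
\]
Using this $h$ times gives
\[ \Sigma_{m+h}(i_1-\kappa h)\le\Sigma_m(i_1). \]
The left sum has at least half as many terms as the right. Each term on the left
is at least $\ell(m+h,mi_0)$. Each term on the right is at most $\ell(m,S)$,
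and this is at most $\ell(0,S)+mD$ by \eqref{eq:Monotone}. Hence
\begin{equation}\label{eq:Summed}
\ell(0,S)\ge\tfrac12\,\ell(m+h,mi_0)-mD.
\end{equation}

\subsection{Lowering the rank}

The non-zero members of $\mathcal Y$ form a compact set, and none is an ideal.
The conditions $\{Y,L\}\subset Y+p^cL$ are closed, become stronger as $c$ grows,
and hold for all $c$ only if $Y$ is an ideal. So there is a single
$c=c(L,\mathcal Y)$ for which they fail for every non-zero $Y\in\mathcal Y$.

We may therefore choose $v\in L$, and a linear form $f:L\to\Z_p$ vanishing on
$Y$, such that the form $x\mapsto f(\{x,v\})$ on $Y$ is not divisible by $p^c$.
Its kernel $Y'\subset Y$ is a summand of rank $t-1$. Its values on $Y_j$ lie in
$p^j\Z_p$, so $Y_j\subset Y'+p^{j-c}Y$ for $j\ge c$. In particular
\[ H(m+h,mi_0)\subset Y'+p^{h-c}L. \]
The induction hypothesis and \eqref{eq:Summed} now yield
\[
\ell(H)\ge\tfrac12\eta_{t-1}h-O(1)\ge\frac{\eta_{t-1}}{96\kappa m}R-O(1).
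\]
This proves \eqref{eq:Induction}, and with it Theorem \ref{thm:Technical}.

\section{The Coinvariant Bound}
\label{sect:Coinv}

We deduce Theorem \ref{thm:Coinv}. We may assume $M\ne0$. Since
$\dim M_H\le\dim M_{H\cap U}$ and $[U:H\cap U]\asymp[K:H]$, we may also replace
$H$ by $H\cap U$.

For (b), let $Y$ be the intersection of $L$ with the Lie algebra of $\Delta$.
The summands of $Y$ form an admissible set. We have $\Delta\cap U\subset Y$, so
$\Delta U_R\cap U\subset Y+p^RL$, and Theorem \ref{thm:Technical} applies.

For (a), the set of all proper summands is admissible, because $\g$ is simple.
Let $[U:H]=p^\nu$ with $\nu\ge1$, and put $R=\lfloor(\nu-1)/2D\rfloor$. We claim
that the $\Z_p$-span of $H$ does not contain $p^RL$. Suppose it does. For
$s\ge R$, any $z\in p^{s+R}L$ is then a finite sum $\sum a_ix_i$ with $x_i\in H$
and $a_i\in p^s\Z_p$. The group product of the elements $a_ix_i$ lies in $H$,
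and by \eqref{eq:Product} it is congruent to $z$ modulo $p^{s+R+1}L$. Thus
$U_k\subset HU_{k+1}$ for all $k\ge2R$. As $H$ is open, it contains $U_{2R}$,
and so $\nu\le2RD$. This contradicts the choice of $R$.

By elementary divisors, the claim gives $H\subset Y+p^RL$ for a summand $Y$ of
rank $D-1$. Theorem \ref{thm:Technical} then shows
$\ell(H)\ge\delta\nu-O(1)$, which is (a).

\section{Cohomology}
\label{sect:Cohomology}

We turn to Theorem \ref{thm:Cohomology}. Its last sentence follows from the
rest: in characteristic zero, restriction from $\Gamma_H$ to $\Gamma_{H\cap U}$
is injective on cohomology, and $\tau|_{H\cap U}$ is a sum of at most $[K:U]$
irreducibles. For $H\subset U$ we may replace $\Gamma$ by $\Gamma_U$ and $K$ by
$U$, since $L^2$-Betti numbers are multiplied by the index.

By Shapiro's lemma, the groups in \eqref{eq:ModP} and \eqref{eq:CharZero} are
$H^i(\Gamma,W)$, with $W=\F_p[U/H]$ and $W=(\Ind_H^U\tau)\otimes V$
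respectively. In the first case Theorem \ref{thm:Coinv}(a), for
$M=\Omega/a\Omega$, says that
\begin{equation}\label{eq:PermBound}
\dim\bigl(\F_p[U/H]\big/a\,\F_p[U/H]\bigr)\ll_a[U:H]^{1-\delta}
\qquad(0\ne a\in\Omega).
\end{equation}

\subsection{Coefficients of characteristic zero}

The analogue of \eqref{eq:PermBound} in the second case comes from a good choice
of lattice, as in \cite{Ma}.

\begin{lem}\label{lem:Lattice}
For $0\ne a\in\Lambda$ and $W=(\Ind_H^U\tau)\otimes V$, we have
$\dim W/aW\ll_a(\dim W)^{1-\delta/2}$.
\end{lem}

\begin{proof}
Dividing by a power of $p$, we may assume that $a$ is non-zero in $\Omega$.

First consider a non-trivial $V$. Fix a split maximal torus and a Borel subgroup
$P$ containing it, and let $v\in V$ be a highest weight vector, of weight
$\lambda$. Let $\overline V$ be the reduction modulo $p$ of the lattice spanned
by the orbit $Uv$, and let $H_V$ be the stabilizer of $\bar v\in\overline V$.
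The pro-$p$ group $P\cap U$ acts on $v$ by a character, so it lies in $H_V$.

For each positive root $\gamma$, let $u_\gamma$ be a topological generator of
the intersection of $U$ with the root group of $-\gamma$. Let $q_\gamma$ be the
least power of $p$ exceeding $\langle\lambda,\gamma^\vee\rangle$. The
representation theory of $SL(2)$ gives $(u_\gamma-1)^{q_\gamma}v=0$, so
$u_\gamma^{q_\gamma}\in H_V$. Multiplication identifies the product of the
negative root groups and $P$ with an open subset of the group, with Jacobian
bounded below on compact sets. Comparing Haar measures and using Weyl's
dimension formula, we get
\[ [U:H_V]\ll\prod_{\gamma>0}q_\gamma\ll\dim V. \]
Since $\overline V$ is a quotient of $\F_p[U/H_V]$, \eqref{eq:PermBound} gives
\begin{equation}\label{eq:VBound}
\dim\overline V/a\overline V\ll_a(\dim V)^{1-\delta}.
\end{equation}
Of course this holds for trivial $V$ too.

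Irreducible representations of finite $p$-groups are monomial. So
$\Ind_H^U\tau=\Ind_{H'}^U\chi$ for an open subgroup $H'$ and a character $\chi$
of $p$-power order, and $\chi$ has trivial reduction. Hence $W$ has a stable
lattice whose reduction is a scalar extension of
\[ \overline W=\F_p[U/H']\otimes\overline V, \]
and $\dim W/aW\le\dim\overline W/a\overline W$. All composition factors of
either tensor factor are trivial. So $\overline W$ is an iterated extension of
$\dim V$ copies of $\F_p[U/H']$, and also of $[U:H']$ copies of $\overline V$.
The dimension of the cokernel of $a$ is subadditive in extensions, so
\eqref{eq:PermBound} and \eqref{eq:VBound} give
\[
\dim W/aW\ll_a\dim W\cdot\min\bigl([U:H']^{-\delta},(\dim V)^{-\delta}\bigr).
\]
As $\dim W=[U:H']\dim V$, the lemma follows.
\end{proof}

\subsection{The main term}

Let $\mathcal O=\Omega$ and $E=(\dim W)^{1-\delta}$ in the first case, and let
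$\mathcal O=\Lambda$ and $E=(\dim W)^{1-\delta/2}$ in the second. By
\eqref{eq:PermBound} and Lemma \ref{lem:Lattice}, every finitely generated
torsion $\mathcal O$-module $M$ satisfies
$\dim(M\otimes_{\mathcal O}W)\ll_ME$.

Now let $M$ have rank $\rho$ over the skew field of fractions of $\mathcal O$.
Choosing $\rho$ independent elements gives a map $\mathcal O^\rho\to M$, and
clearing denominators on the left gives a map $M\to\mathcal O^\rho$. Both have
torsion cokernel. Right exactness of the tensor product therefore shows
\begin{equation}\label{eq:Rank}
\dim(M\otimes_{\mathcal O}W)=\rho\dim W+O_M(E).
\end{equation}

The cohomology $H^*(\Gamma,W)$ is computed by a complex
$\partial_i:W^{n_i}\to W^{n_{i+1}}$, where the $\partial_i$ are matrices over
$\Z[\Gamma]$ that do not depend on $W$. We have
\[
\dim H^i(\Gamma,W)=\dim\operatorname{coker}\partial_{i-1}
+\dim\operatorname{coker}\partial_i-n_{i+1}\dim W.
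\]
Each cokernel is $M\otimes_{\mathcal O}W$, with $M$ the cokernel of the same
matrix over $\mathcal O$. By \eqref{eq:Rank},
$\dim H^i(\Gamma,W)=\beta\dim W+O(E)$, where $\beta$ depends on $\mathcal O$ but
not on $W$. In the first case this is \eqref{eq:ModP}. In the second, take
$H=U_j$ with $\tau$ and $V$ trivial, and let $j\to\infty$. Fact (1) of section
\ref{sect:Quoted} shows that $\beta=b_i^{(2)}(\Gamma)$, and we obtain
\eqref{eq:CharZero}.

\section{Counting Cusp Forms}
\label{sect:CuspForms}

We can now prove Theorem \ref{thm:Main}. Identify $\C$ with $\overline\Q_p$.
Take $K=SL(n,\Z_p)$ and $\Gamma=SL(n,\Z)\cap K_1(N)$, which is dense in $K$.

In case (b), put $\widetilde H=GL(n,\Z_p)$. In case (a), let $\widetilde H$ be
the product of the scalars $\Z_p^\times$ and the $p$-component of $K_1(p^a)$.
Let $\tau$ be the character of $\widetilde H$ that is the given central
character on the first factor and trivial on the second. By fact (4), such a
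character exists if there is anything to count. In both cases $\widetilde H$
contains the scalars and has surjective determinant, and every $\pi$ being
counted satisfies
\[ (\pi_f\otimes\tau^\vee)^{\widetilde H\times K_1^p(N)}\ne0, \]
where $K_1^p(N)$ is the part of $K_1(N)$ away from $p$.

Put $H=\widetilde H\cap K$. By strong approximation,
\[
GL(n,\A_\Q)=GL(n,\Q)\cdot\R^+SL(n,\R)\cdot\bigl(\widetilde H\times K_1^p(N)\bigr).
\]
So restriction to $SL(n,\R)$ embeds the direct sum of the $\pi_\infty$ into the
space of $\tau^\vee$-valued cusp forms for $\Gamma_H$. Apply fact (3) to the
kernel of $\tau$ in $\Gamma_H$, tensor with $\tau^\vee$, and take invariants
under the finite quotient. The number of $\pi$ is then at most
\[ \sum_{i<n(n+1)/2}\dim H^i(\Gamma_H,\tau^\vee\otimes V). \]

The subgroup $\Z_p^\times H$ has index at most
$[\Z_p^\times:(\Z_p^\times)^n]$ in $\widetilde H$, so $\tau^\vee|_H$ is a sum of
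boundedly many irreducibles. By fact (2), $b_i^{(2)}(\Gamma)=0$ for all $i$.
Theorem \ref{thm:Cohomology} therefore bounds the sum by
\[ O\bigl(([K:H]\dim\tau\dim V)^{1-\delta/2}\bigr). \]
In case (a), $[K:H]\asymp p^{(n-1)a}$ and $\dim\tau=1$. In case (b), $H=K$. This
proves the theorem with $\delta_0=\delta/2$, where $D=n^2-1$.

\section{The Limits of the Method}
\label{sect:Limits}

Some hypothesis on ideals is needed in Theorem \ref{thm:Coinv}. If $\Delta$ is
an infinite closed normal subgroup of $U$, then $M=\F_p[[U/\Delta]]$ is torsion,
but $\dim M_H=[U:H]$ whenever $H\supset\Delta$.

Nor can one keep the full saving $p^{-R}$ of Harris' estimate. In $SL(2,\Z_p)$,
let $\Delta$ be the upper triangular subgroup of $U$, let $u\in\Delta$ be a
non-trivial unipotent element, and let $M=\Omega/(u-1)\Omega$. For
$H=\Delta U_R$, the dimension of $M_H$ is the number of orbits of $u$ on $U/H$.
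This set is a fixed disc about $0$ in $\Z_p$, taken modulo $p^{R+O(1)}$, on
which $u$ acts by a map $x\mapsto x/(1+cx)$. It has $\asymp p^R$ points, of
which $\gg p^{R/2}$ are fixed. So no exponent above $\frac12$ is possible there.
Our exponent is far smaller, and we have not tried to improve it.

Finally, the prime $p$ and the tame level $N$ are fixed throughout, since we
have no useful control on the constant in \eqref{eq:Harris} as they vary. Large
prime conductor is therefore not covered. The cusp forms enter only through a
complex of integral matrices, so we also say nothing about the multiplicity of a
generalized principal series with $r\ne0$, or with $d$ even.

\end{document}
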